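\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb R}\def\CC{\mathbb C}\def\ZZ{\mathbb Z}
\def\A{\mathcal A}\def\N{\mathcal N}
\def\be{\mathbf e}\def\bn{\mathbf n}
\def\ve{\varepsilon}\def\vp{\varphi}

\title{\sc The Figure-Eight and Marchal's Family\\ as Unique Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For the three-body problem with equal masses, we prove that the figure-eight minimizer of Chenciner and Montgomery is unique. It remains the only minimizer when the bodies may leave the plane, and when either of its two symmetries is dropped. We also prove the variational form of Marchal's conjecture: the minimizers defining the family $P_{12}$ are unique, and they form a continuous arc from Lagrange's triangle to the eight. The proofs use an obstacle problem in which the eight marks the transition between two phases. They need no computer assistance and hold for every homogeneous attracting potential of negative degree.
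\end{abstract}

\section{Introduction}

Three unit masses $x_0,x_1,x_2$ in a Euclidean space, with $x_0+x_1+x_2=0$, move according to
\begin{equation}\label{eq:newton}
\ddot x_i=-\sum_{j\ne i}w_{ij}(x_i-x_j),\qquad w_{ij}=\alpha|x_i-x_j|^{-\alpha-2}.
\end{equation}
Indices are taken modulo $3$ and $\alpha>0$ is fixed; Newton's law is $\alpha=1$. The action of an $H^1$ path is
\[
\A(I;x)=\int_I\Big(\frac12\sum_i|\dot x_i|^2+\sum_{i<j}|x_i-x_j|^{-\alpha}\Big)dt,
\qquad \A(x):=\A([0,1];x).
\]
A \emph{choreography} is a loop $x_j(t)=\gamma(t+4j)$, where $\gamma$ has period $12$; other periods follow by scaling. Chenciner and Montgomery \cite{CM} obtained the figure-eight, found numerically by Moore \cite{Mo}, by minimizing the action among plane curves $\gamma=(\gamma^1,\gamma^2)$ with
\begin{align}
\gamma(-t)&=-\gamma(t),\label{eq:odd}\\
\gamma(t+6)&=(-\gamma^1(t),\gamma^2(t)).\label{eq:cyc}
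\end{align}
Their argument leaves several questions open \cite{C1,C2}. Is the minimizer unique? Is it planar when the problem is posed in space? Does one get the same orbit by imposing only \eqref{eq:odd} (the group $D_3$), or only \eqref{eq:cyc} (the group $\ZZ_6$)?

Marchal \cite{Ma} embedded this problem in a one-parameter family. To describe it, we attach to a path on $[0,1]$ the Jacobi vectors
\[
a=\frac{x_2(0)-x_1(0)}{\sqrt2},\quad b=\sqrt{\tfrac32}\,x_0(0),\quad
c=\frac{x_0(1)-x_1(1)}{\sqrt2},\quad d=\sqrt{\tfrac32}\,x_2(1).
\]
We write $\RR^3=\CC\times\RR$, call $\CC$ the horizontal plane, and put $\be=(1,0)$, $\bn=(e^{i\theta},0)$.

\begin{definition}
For $\theta\in(\pi/6,\pi/2]$, \emph{Marchal's class} $\Gamma_\theta$ is the space of $H^1$ paths in $\RR^3$, defined on $[0,1]$, such that
\[
a\perp\be,\qquad b\in\RR\be,\qquad c\in\RR\bn,\qquad d\perp\bn .
\]
\end{definition}

The customary parameter is $u=\pi/2-\theta$. Let $R$ be the half-turn about $\RR\be$ and $M$ the reflection in $\bn^\perp$. A path in $\Gamma_\theta$ extends to all times by
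\begin{equation}\label{eq:ext}
x_{-j}(-t)=Rx_j(t),\qquad x_{1-j}(2-t)=Mx_j(t),
\end{equation}
and the extension belongs to
\[
\Lambda_\theta=\{x\in H^1_{\rm loc}(\RR):\ x_{j+1}(t+2)=Sx_j(t)\},\qquad S=MR.
\]
Here $S(\zeta,h)=(-e^{2i\theta}\zeta,-h)$, so the elements of $\Lambda_\theta$ are choreographies in a frame rotating about the vertical axis. When $\theta=\pi/2$ we identify $\RR^2$ with $\be^\perp$ through $(\gamma^1,\gamma^2)\mapsto(i\gamma^2,\gamma^1)$. In this plane $\Lambda_{\pi/2}$ reduces to the choreographies satisfying \eqref{eq:cyc}, and \eqref{eq:ext} to those satisfying both \eqref{eq:odd} and \eqref{eq:cyc}.

The minimizers in $\Gamma_\theta$, for $\pi/3\le\theta\le\pi/2$, constitute the family $P_{12}$. They are expected to form a continuous arc joining Lagrange's solution to the planar eight \cite{Ma,C1,CF}.

We approach all these questions through an obstacle problem. Let the bodies move in the Hilbert space $\ell^2$, and replace the prescribed angle between $b$ and $c$ by a lower bound on it. For $\theta\in(\pi/6,\pi)$, set
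\[
K_\theta=\{x:\ a\cdot b=0,\ \ c\cdot d=0,\ \ b\cdot c\le|b||c|\cos\theta\},
\qquad m(\theta)=\inf_{K_\theta}\A .
\]
Note that $\Gamma_\theta\subset K_\theta$ for $\theta\le\pi/2$. A path can meet the last condition either by opening the angle or by sitting at the vertex $b=0$ of the obstacle. We call it \emph{outer} if $b\neq0$ and \emph{inner} if $b=0$. Two paths are \emph{congruent} if a linear isometry between their closed spans maps one to the other.

\begin{proposition}\label{prop:alt}
For every $\theta\in(\pi/6,\pi)$ the level $m(\theta)$ is achieved by a collision-free solution of \eqref{eq:newton}, unique up to congruence. Moreover:
\begin{enumerate}
\item[(1)] if $\theta<\pi/2$ the minimizer is outer, it spans at most three dimensions, the angle between $b$ and $c$ equals $\theta$, and the angular momentum is not zero;
\item[(2)] if $\theta\ge\pi/2$ the minimizer is inner, planar and independent of $\theta$, and the angular momentum is zero.
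\end{enumerate}
\end{proposition}

The outer phase gives Marchal's family, and the transition gives the eight. These are our main results.

\begin{theorem}\label{thm:marchal}
For every $\theta\in(\pi/6,\pi/2]$ the action has a minimizer $x^\theta$ in $\Gamma_\theta$, unique up to the maps $(\zeta,h)\mapsto(\pm\zeta,\pm h)$. It extends to a collision-free solution of \eqref{eq:newton}. With a suitable choice of signs:
\begin{enumerate}
\item[(1)] $\theta\mapsto x^\theta\in H^1$ is continuous, and it is real analytic on $(\pi/3,\pi/2]$, where $x^\theta$ is a nondegenerate minimizer;
\item[(2)] $x^\theta$ is a uniformly rotating equilateral triangle for $\theta\le\pi/3$, it lies in no fixed plane for $\pi/3<\theta<\pi/2$, and it lies in $\be^\perp$ for $\theta=\pi/2$;
\item[(3)] every minimizer of $\A([-1,1];\cdot)$ in $\Lambda_\theta$ is, after a time translation and a rotation about the vertical axis, the extension of a minimizer in $\Gamma_\theta$.
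\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:eight}
The minimizer among planar choreographies satisfying \eqref{eq:odd} and \eqref{eq:cyc} is $x^{\pi/2}$, and it is unique up to reflections in the coordinate axes. Moreover, this orbit is:
\begin{enumerate}
\item[(1)] the only minimizer among planar choreographies satisfying \eqref{eq:cyc}, up to these reflections and time translations;
\item[(2)] the only minimizer, up to congruence, among choreographies in $\RR^N$ satisfying \eqref{eq:odd}, for every $N\ge2$;
\item[(3)] the only collision-free choreographic solution, up to congruence, which satisfies \eqref{eq:odd} and is collinear only at the times $t\in2\ZZ$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (3) assumes no minimality. To identify a numerically validated symmetric orbit with the minimizer, it is thus enough to check that it has no further collinear instant. We do not perform that check here.
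\end{remark}

The existence of collision-free minimizers in these classes is known \cite{CM,Ma,C1,FT}; see \cite{BFT} for all planar symmetry groups. Local results near the numerical eight, including linear stability, were proved by computer in \cite{KZ,KS}. Chenciner, F\'ejoz and Montgomery \cite{CFM} continued the eight to rotating frames under a nondegeneracy hypothesis verified numerically. The closest work is that of Calleja, Garc\'ia-Azpeitia, H\'enot, Lessard and Mireles James \cite{CGH}. They proved by computer, for $\alpha=1$, that a branch of \emph{solutions} with Marchal's symmetry joins Lagrange's triangle to an eight, which settles the continuation form of his conjecture. Their method does not compare that branch with the other paths in the class. As far as we know, the uniqueness of the minimizers, their continuity, their planarity at $\theta=\pi/2$ and the two questions on smaller groups had remained open.

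Our scheme has a parallel in the study of anisotropic Kepler problems by Barutello, Terracini and Verzini \cite{BTV}, whose terms inner and outer we adopt. They minimize against an obstacle, show that the resulting jumps are the same for all minimizers, and find the desired orbit at the transition between inner and outer minimizers. Here the reaction of the obstacle takes the place of their velocity jump.

To compare minimizers we use convexity in the squared distances. Such hidden convexity is classical for elliptic equations \cite{BBL}. Gram matrices were brought to the $n$-body problem in any dimension in \cite{AC}, and our quadratic form $\widehat Q$ is an analogue of Connelly's stress matrix \cite{Co}. Convexity was combined with Poincar\'e inequalities, for relative equilibria, in \cite{BT,CF}, and monotone rearrangements of choreographies appear in \cite{Yu}.

Section \ref{sec:hor} treats horizontal paths, where all is explicit. Section \ref{sec:con} solves the obstacle problem and computes the reaction, and Section \ref{sec:lev} deduces Proposition \ref{prop:alt}. In Sections \ref{sec:mar} and \ref{sec:per} we return to finite dimension and prove the theorems. A compactness lemma is left to the appendix.

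\subsubsection*{Notations}

Let $E=\{z\in\RR^3:z_0+z_1+z_2=0\}$, with the orthonormal bases
\[
q=\tfrac{(2,-1,-1)}{\sqrt6},\quad p=\tfrac{(0,-1,1)}{\sqrt2}\qquad\text{and}\qquad
p'=\tfrac{(1,-1,0)}{\sqrt2},\quad q'=\tfrac{(-1,-1,2)}{\sqrt6}.
\]
We identify $E$ with $\CC$ by $q=1$, $p=i$; then $p'=e^{i\pi/6}$ and $q'=ip'$. For $v\in E$ we put $x[v]=\sum v_jx_j$, so that
\[
a=x(0)[p],\quad b=x(0)[q],\quad c=x(1)[p'],\quad d=x(1)[q'].
\]
The Gram form $(v,v')\mapsto x[v]\cdot x[v']$ is a linear function of the three squared distances. The \emph{component} of $x$ along a vector $\xi$ is the path $(\xi\cdot x_0,\xi\cdot x_1,\xi\cdot x_2)$ in $E$. We call paths in $E$ \emph{scalar}; for them $a,b,c,d$ are numbers.

We write $x\oplus y$ for the path $(x_j,y_j)$ in $\ell^2\oplus\ell^2\simeq\ell^2$. By the Cauchy--Schwarz inequality, $K_\theta$ is closed under $\oplus$ when $\theta\le\pi/2$. For a collision-free $x$, with $w_{ij}$ as in \eqref{eq:newton}, let
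\[
Q_x(y)=\int_0^1\Big(\sum_i|\dot y_i|^2-\sum_{i<j}w_{ij}|y_i-y_j|^2\Big)dt .
\]
This is the sum of the values of $Q_x$ on the components of $y$ in any orthonormal basis. Squared distances add under $\oplus$, and $f(s)=s^{-\alpha/2}$ is strictly convex, with $w_{ij}=-2f'(|x_i-x_j|^2)$. Hence
\begin{align}
\A(x\oplus\sqrt\ve\,y)&=\A(x)+\tfrac\ve2Q_x(y)+o(\ve),\label{eq:der}\\
\A(y)-\A(x)&\ge\tfrac12\big(Q_x(y)-Q_x(x)\big),\label{eq:tan}\\
\A\big((x\oplus y)/\sqrt2\big)&\le\tfrac12\big(\A(x)+\A(y)\big).\label{eq:mid}
\end{align}
The last inequality holds for any two paths of finite action. Equality in \eqref{eq:tan} or \eqref{eq:mid} forces $x$ and $y$ to have the same mutual distances at all times.

\section{The Horizontal Case}\label{sec:hor}

We first recover a known picture \cite{Ma,C1,CF} by means of \eqref{eq:der} and \eqref{eq:tan}. Let $\vp=\theta-\pi/6$ and define the horizontal path
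\[
L(t)[v]=\rho e^{i\vp t}v,\qquad\text{where }\ 3\alpha(2\rho^2)^{-1-\alpha/2}=\vp^2 .
\]
It is a rotating equilateral triangle with $(a,b,c,d)=\rho(i,1,e^{i\theta},ie^{i\theta})$, so $L\in\Gamma_\theta$. Since $\sum_{i<j}|y_i-y_j|^2=3|y|^2$, we have
\[
Q_L(y)=\int_0^1\big(|\dot y|^2-\vp^2|y|^2\big)dt,\qquad Q_L(L)=0 .
\]

\begin{lemma}\label{lem:hor}
For $\theta\in(\pi/6,\pi/2]$, $L$ minimizes $\A$ among the horizontal paths of $\Gamma_\theta$. If $\theta>\pi/3$, it does not minimize $\A$ in $\Gamma_\theta$.
\end{lemma}
\begin{proof}
Write a horizontal path as $y[v]=\zeta_+v+\zeta_-\bar v$, so that $|y|^2=2|\zeta_+|^2+2|\zeta_-|^2$. It lies in $\Gamma_\theta$ exactly when $\zeta_\pm(0)\in\RR$ and $\zeta_\pm(1)\in\RR e^{i(\theta\mp\pi/6)}$. Under these conditions the eigenvalues of $\int|\dot\zeta_\pm|^2$ are $(\theta\mp\pi/6+l\pi)^2$, $l\in\ZZ$, and all are at least $\vp^2$. So $Q_L(y)\ge0$, and \eqref{eq:tan} gives the first claim.

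The scalar path $z(t)=e^{i\pi t/6}p$ has $b=c=0$. Placing it on the vertical axis, we get $L\oplus\sqrt\ve z\in\Gamma_\theta$. As $Q_L(z)=(\pi/6)^2-\vp^2$, the second claim follows from \eqref{eq:der}.
\end{proof}

\section{Constrained Minimizers}\label{sec:con}

From now on $\theta\in(\pi/6,\pi/2]$, unless otherwise stated.

\begin{lemma}\label{lem:ex}
There is $C$ such that $|x(0)|\le C\|\dot x\|_{L^2}$ on $K_\theta$, and $m(\theta)$ is achieved.
\end{lemma}
\begin{proof}
Suppose that $x^n\in K_\theta$ satisfy $|x^n(0)|=1$ and $\|\dot x^n\|_{L^2}\to0$. Along a subsequence the Gram forms of $x^n(0)$ converge to a form $B$ of trace $1$. Since $x^n(1)-x^n(0)\to0$, we have $B(p,q)=B(p',q')=0$. Thus $B$ is diagonal in two orthonormal bases making an angle $\pi/6$, and $B=\frac12\mathrm{Id}$. The obstacle condition then gives $\cos(\pi/6)\le\cos\theta$, which is false.

As $m(\theta)\le\A(L)<\infty$, minimizing sequences are bounded in $H^1$. By Lemma \ref{lem:comp} we may assume that one of them converges uniformly and weakly in $H^1$. The limit belongs to $K_\theta$. It is a minimizer by Fatou's lemma and the weak lower semicontinuity of the kinetic term.
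\end{proof}

\begin{lemma}\label{lem:coll}
A minimizer $x$ has no collision on $[0,1]$; in particular $c\ne0$. If $\theta<\pi/2$, then also $b\ne0$.
\end{lemma}
\begin{proof}
Put $s_{ij}=|x_i-x_j|^2$. Comparing $x$ with $x\oplus\sqrt\ve L\in K_\theta$ we obtain
\[
\sum_{i<j}\int_0^1\frac{f(s_{ij})-f(s_{ij}+2\rho^2\ve)}{\ve}\,dt\le\frac12\|\dot L\|_{L^2}^2 .
\]
By Fatou's lemma $s_{ij}^{-1-\alpha/2}$ is integrable. If $s_{ij}(t_0)=0$, then $s_{ij}(t)\le C|t-t_0|$ because $x\in H^1$, and this contradicts integrability.

Now suppose that $\theta<\pi/2$ and $b=0$. Let $T$ be the motionless equilateral triangle $T[v]=v$, which satisfies $a\cdot b=c\cdot d=0$. For $x\oplus\sqrt\ve\,T$ the product $b\cdot c$ is $O(\ve)$, while $|b||c|\ge\sqrt\ve\,|c(x)|$. For small $\ve$ this path lies in $K_\theta$, and its action is smaller than $\A(x)$.
\end{proof}

We fix a minimizer $x$ and compute the reaction of the obstacle. Let $k=|c(x)|/|b(x)|$ if $\theta<\pi/2$, and $k=1$ if $\theta=\pi/2$. For any path $y$, with Jacobi vectors $a,b,c,d$, define
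\[
G(y)=2\,b\cdot c-\big(k|b|^2+k^{-1}|c|^2\big)\cos\theta .
\]
By the inequality of the means, $G\le0$ on $K_\theta$.

\begin{proposition}\label{prop:mult}
There are $\lambda,\mu\in\RR$ and $\nu>0$ such that
\[
\widehat Q(y):=Q_x(y)+2\lambda\,a\cdot b+2\mu\,c\cdot d+\nu G(y)\ge0\qquad\text{for every path }y.
\]
Moreover $Q_x(x)=G(x)=\widehat Q(x)=0$.
\end{proposition}
\begin{proof}
Dilations preserve $K_\theta$, so $Q_x(x)=0$. Let $y$ satisfy $a\cdot b=c\cdot d=0$ and $G(y)<0$. Along $x\oplus\sqrt\ve\,y$, the quantity $b\cdot c-|b||c|\cos\theta$ has derivative $G(y)/2$ at $\ve=0$. This path therefore lies in $K_\theta$ for small $\ve$, and \eqref{eq:der} gives $Q_x(y)\ge0$.

As $y$ ranges over all paths, the points $(Q_x(y),G(y),2a\cdot b,2c\cdot d)$ form a convex cone in $\RR^4$, because the four entries are quadratic and add under $\oplus$. We have shown that this cone misses the convex set $\{(r_1,r_2,0,0):r_1,r_2<0\}$. Separating the two sets, we find $(\nu_0,\nu,\lambda,\mu)\ne0$, with $\nu_0,\nu\ge0$, such that
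\[
\nu_0Q_x(y)+\nu G(y)+2\lambda\,a\cdot b+2\mu\,c\cdot d\ge0\qquad\text{for every }y.
\]
Suppose $\nu_0=0$. On scalar paths the left side is then a nonnegative quadratic form in four free real variables $a,b,c,d$, with nonpositive trace. It must vanish, so $\nu=\lambda=\mu=0$, a contradiction. We may thus take $\nu_0=1$.

The triangle $T$ has $Q_x(T)<0$, which forces $\nu>0$. Finally $0\le\widehat Q(x)=\nu G(x)\le0$.
\end{proof}

Let $\N$ be the space of scalar paths on which $\widehat Q$ vanishes. Each $z\in\N$ minimizes $\widehat Q$, so it solves
\begin{equation}\label{eq:bvp}
\begin{aligned}
\ddot z_i&=-\textstyle\sum_{j\ne i}w_{ij}(z_i-z_j),\\
\dot z(0)&=\lambda b\,p+(\lambda a+\nu c-\nu kb\cos\theta)\,q,\\
\dot z(1)&=-(\mu d+\nu b-\nu k^{-1}c\cos\theta)\,p'-\mu c\,q' .
\end{aligned}
\end{equation}
Since $z(0)=ap+bq$ and $z(1)=cp'+dq'$, uniqueness for the Cauchy problem gives
\begin{equation}\label{eq:cauchy}
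z\in\N\ \text{ and }\ \big(a=b=c=0\ \text{ or }\ b=c=d=0\big)\quad\implies\quad z=0 .
\end{equation}

\begin{lemma}\label{lem:span}
The minimizer $x$ solves \eqref{eq:newton}, moves in the span of $a,b,c$, and satisfies $b\cdot c=|b||c|\cos\theta$. Its angular momentum is $\nu\,b\wedge c$.
\end{lemma}
\begin{proof}
Since $\widehat Q\ge0$ and $\widehat Q(x)=0$, every component of $x$ lies in $\N$. This gives \eqref{eq:newton}. By \eqref{eq:cauchy}, the component along a vector orthogonal to $a,b,c$ vanishes. The equality for $b\cdot c$ is $G(x)=0$. Finally, by \eqref{eq:bvp},
\[
\sum_j x_j\wedge\dot x_j=a\wedge\dot x(0)[p]+b\wedge\dot x(0)[q]=\nu\,b\wedge c.\qedhere
\]
\end{proof}

\section{Level Estimates}\label{sec:lev}

The reaction found for one minimizer controls the level of every competitor. Indeed, \eqref{eq:tan} gives
\begin{equation}\label{eq:level}
2\big(\A(y)-\A(x)\big)\ \ge\ Q_x(y)=\widehat Q(y)-\nu G(y)\ \ge\ 0,\qquad y\in K_\theta .
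\end{equation}

\begin{proposition}\label{prop:uniq}
The components of all minimizers in $K_\theta$ solve \eqref{eq:bvp} with the same $w_{ij},k,\lambda,\mu,\nu$. All minimizers are congruent.
\end{proposition}
\begin{proof}
If $y$ is a minimizer, equality holds throughout \eqref{eq:level}. So $y$ has the mutual distances of $x$, and $\widehat Q(y)=G(y)=0$. In particular its components lie in $\N$.

We claim that the triple $(a,b,c)$ has the same Gram matrix for $x$ and for $y$. The lengths $|a|,|b|,|c|$ are fixed by the mutual distances, $a\cdot b=0$, and $b\cdot c$ is fixed by $G=0$. For the last entry, \eqref{eq:bvp} gives
\[
\frac{d}{dt}\Big|_{t=0}\,y[p]\cdot y[q]=\lambda\big(|a|^2+|b|^2\big)+\nu\,a\cdot c .
\]
The left side depends only on the mutual distances, and $\nu>0$. This proves the claim. After an isometry $x$ and $y$ have the same $a,b,c$, and then $x=y$ by \eqref{eq:cauchy}.
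\end{proof}

To locate the transition we need one more estimate, which comes from a rearrangement.

\begin{lemma}\label{lem:rearr}
If a scalar path $z$ has $a=c=0$ and $b\ne0$, then $Q_x(z)>0$.
\end{lemma}
\begin{proof}
Let $g=z_0-z_1$ and $h=z_0-z_2$. The assumptions read $g(1)=0$ and $g(0)=h(0)\ne0$. Put
\[
\tilde g(t)=\int_t^1|\dot g|,\qquad \tilde h(t)=\tilde g(0)+\int_0^t|\dot h|,
\]
and define the scalar path $\tilde z$ by $\tilde z_0-\tilde z_1=\tilde g$ and $\tilde z_0-\tilde z_2=-\tilde h$.

No distance decreases, since $\tilde g\ge|g|$, $\tilde h\ge|h|$ and $\tilde g+\tilde h\ge|g-h|$. The last inequality is strict near $t=0$. The kinetic energy does not increase:
\[
3|\dot{\tilde z}|^2=\dot g^2+\dot h^2+(|\dot g|-|\dot h|)^2\le\dot g^2+\dot h^2+(\dot g-\dot h)^2=3|\dot z|^2 .
\]
Hence $Q_x(z)>Q_x(\tilde z)$. From $\tilde g(0)=\tilde h(0)$ and $\tilde g(1)=0$ we see that $\tilde z$ has $b=c=0$. Therefore $Q_x(\tilde z)=\widehat Q(\tilde z)\ge0$.
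\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alt}]
For $\theta\le\pi/2$, existence, absence of collisions and uniqueness are proved above. Part (1) follows from Lemmas \ref{lem:coll} and \ref{lem:span}.

Let $\theta=\pi/2$ and suppose that $b\ne0$. Since $a\cdot b=b\cdot c=0$, the component $z$ of $x$ along $b$ satisfies the hypotheses of Lemma \ref{lem:rearr}. But all the boundary terms of $\widehat Q(z)$ vanish, so $Q_x(z)=\widehat Q(z)=0$, a contradiction. Thus $b=0$, and by Lemma \ref{lem:span} the motion is planar with zero angular momentum.

For $\theta>\pi/2$ we have $K_\theta\subset K_{\pi/2}$, and $K_\theta$ contains every path of $K_{\pi/2}$ with $b=0$. The two sets therefore have the same minimizers.
\end{proof}

Estimate \eqref{eq:level} is also a sufficient condition for minimality. We use it to complete Lemma \ref{lem:hor}.

\begin{lemma}\label{lem:lag}
If $\theta\le\pi/3$, then $L$ achieves $m(\theta)$.
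\end{lemma}
\begin{proof}
Define $\widehat Q$ with $L$ in place of $x$ and with
\[
k=1,\qquad\lambda=-\vp,\qquad\mu=\vp,\qquad\nu=2\vp/\sin\theta .
\]
By \eqref{eq:level} it suffices to show that $\widehat Q\ge0$ on scalar paths. Substitution shows that the two components of $L$ solve \eqref{eq:bvp}, so adding them to $z$ does not change $\widehat Q(z)$. Their initial values span $E$, and we may assume $z(0)=0$.

For given $z(1)$, the form $Q_L$ is then least at $z(1)\sin(\vp t)/\sin\vp$, where it equals $\vp\cot\vp\,|z(1)|^2$. Hence
\[
\widehat Q(z)\ge\vp\big[(\cot\vp-2\cot\theta)\,c^2+2cd+\cot\vp\;d^2\big].
\]
The bracket is nonnegative if $\cot\vp\,(\cot\vp-2\cot\theta)\ge1$, that is, if $\cot\theta\le\cot2\vp$. This holds because $2\vp\le\theta$.
\end{proof}

\section{Marchal's Minimizers}\label{sec:mar}

We now bring the constrained minimizer back to $\RR^3$.

\begin{lemma}\label{lem:real}
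We have $\min_{\Gamma_\theta}\A=m(\theta)$. Exactly one minimizer $x^\theta\in\Gamma_\theta$ has $c\cdot\bn\ge0$ and a nonnegative vertical coordinate of $a$. It satisfies part (2) of Theorem \ref{thm:marchal}. For $\theta>\pi/3$, the vectors $a,\be,\bn$ are linearly independent.
\end{lemma}
\begin{proof}
Let $x$ achieve $m(\theta)$. If $\theta<\pi/2$, embed the span of $a,b,c$ isometrically in $\RR^3$ so that $b=|b|\be$ and $c=|c|\bn$. If $\theta=\pi/2$, embed the span of $a,c$ in $\be^\perp$ so that $c=|c|\bn$. In both cases we get a path in $\Gamma_\theta$. Since $\Gamma_\theta\subset K_\theta$, the two minimum levels agree.

The maps $(\zeta,h)\mapsto(\pm\zeta,\pm h)$ preserve $\Gamma_\theta$, and one of them brings any minimizer to the stated normalization. The Gram matrix of $(a,b,c)$ is the same for all minimizers. It gives $c=|c|\bn$ and $b=|b|\be$, and it determines $a\cdot\bn$ and $|a|$. Together with $a\cdot\be=0$ and the sign condition, this determines $a$. Uniqueness follows from \eqref{eq:cauchy}.

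For $\theta\le\pi/3$ we have $x^\theta=L$ by Lemma \ref{lem:lag}. For $\theta>\pi/3$, Lemma \ref{lem:hor} shows that $x^\theta$ is not horizontal. As it moves in the span of $a,b,c$, and $b,c$ are horizontal, $a$ is not horizontal. So $a,\be,\bn$ are independent, and for $\theta<\pi/2$ the motion spans $\RR^3$.
\end{proof}

\begin{lemma}\label{lem:cont}
The map $\theta\mapsto x^\theta\in H^1$ is continuous on $(\pi/6,\pi/2]$.
\end{lemma}
\begin{proof}
Let $\theta_n\to\theta$. Rotating $x^\theta(t)$ about the vertical axis by the angle $(\theta_n-\theta)t$ gives a path in $\Gamma_{\theta_n}$, so $\limsup m(\theta_n)\le m(\theta)$. The sets $K_\theta$ are nested, hence $x^{\theta_n}$ is bounded in $H^1$ by Lemma \ref{lem:ex}. Every weak limit is a normalized minimizer in $\Gamma_\theta$, and so equals $x^\theta$. The convergence is uniform and the limit has no collision. Thus the potential integrals converge, the kinetic ones do too, and the convergence is strong.
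\end{proof}

\begin{lemma}\label{lem:nondeg}
For $\theta\in(\pi/3,\pi/2]$, $x^\theta$ is nondegenerate in $\Gamma_\theta$ and depends analytically on $\theta$.
\end{lemma}
\begin{proof}
The second variation at $x=x^\theta$ in the direction $y\in\Gamma_\theta$ is
\[
Q_x(y)+4\int_0^1\sum_{i<j}f''(|x_i-x_j|^2)\big((x_i-x_j)\cdot(y_i-y_j)\big)^2dt .
\]
Both terms are nonnegative, the first by \eqref{eq:level}. Suppose that they vanish. Then $\widehat Q(y)=0$, so the components of $y$ lie in $\N$. Moreover
\begin{equation}\label{eq:flex}
x[v]\cdot y[v']+y[v]\cdot x[v']=0\qquad\text{for all }t\text{ and all }v,v'\in E .
\end{equation}
In particular $a(y)\perp a(x)$, $b(y)\perp b(x)$ and $c(y)\perp c(x)$. Hence $c(y)=0$, and $b(y)=0$ if $\theta<\pi/2$. If $\theta=\pi/2$, the component $z$ of $y$ along $\be$ has $a=c=0$ and $Q_x(z)=\widehat Q(z)=0$. Lemma \ref{lem:rearr} then gives $b(y)=0$ again.

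Differentiate \eqref{eq:flex} at $t=0$, with $v=p$ and $v'=q$. By \eqref{eq:bvp} the result is $\nu\,a(y)\cdot c(x)=0$. So $a(y)$ is orthogonal to $a(x)$, $\be$ and $\bn$, and it vanishes by Lemma \ref{lem:real}. Now $y=0$ by \eqref{eq:cauchy}.

The rotations used in Lemma \ref{lem:cont} identify the nearby spaces $\Gamma_{\theta'}$ with $\Gamma_\theta$. The action becomes an analytic function of $\theta'$ and of the path near $(\theta,x^\theta)$. Its Hessian is injective and is a compact perturbation of the identity, hence invertible. The implicit function theorem and Lemma \ref{lem:cont} conclude the proof.
\end{proof}

\section{Periodic Minimizers}\label{sec:per}

It remains to remove symmetries. In each case we add a loop to its mirror image by $\oplus$, and check that the sum respects the obstacle.

\begin{lemma}\label{lem:cyc}
Every $y\in\Lambda_\theta$ satisfies $\A([-1,1];y)\ge2m(\theta)$. If equality holds, then $y$ satisfies \eqref{eq:ext} after a time translation and a rotation about the vertical axis.
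\end{lemma}
\begin{proof}
These translations and rotations preserve $\Lambda_\theta$ and the action. Since $y_j(t+6)=S^3y_j(t)$, the vertical coordinate of $y_0-y_1$ vanishes at some time. We may therefore assume that $c(y)\in\RR\bn$.

Put $y_j^*(t)=Ry_{-j}(-t)$ and $y^\pm=(y\pm y^*)/2$. As $RS^{-1}=SR=M$, these paths lie in $\Lambda_\theta$. The path $y^+$ satisfies \eqref{eq:ext}, so it restricts to an element of $\Gamma_\theta$. The path $y^-$ satisfies \eqref{eq:ext} with $-R,-M$ in place of $R,M$, so
\[
a(y^-)\in\RR\be,\qquad b(y^-)\perp\be,\qquad c(y^-)\perp\bn,\qquad d(y^-)\in\RR\bn .
\]
Our normalization forces $c(y^-)=0$. Hence $Y=y^+\oplus y^-$ has $a\cdot b=c\cdot d=0$ and
\begin{equation}\label{eq:chain}
b(Y)\cdot c(Y)\le|b(y^+)|\,|c(Y)|\cos\theta\le|b(Y)|\,|c(Y)|\cos\theta .
\end{equation}
Thus $Y\in K_\theta$. It is congruent to $(y\oplus y^*)/\sqrt2$, and \eqref{eq:mid} gives
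\[
2m(\theta)\le2\A(Y)\le\A(y)+\A(y^*)=\A([-1,1];y).
\]
In case of equality $Y$ is a minimizer, and then $b(y^-)=0$. For $\theta<\pi/2$ this follows from Lemma \ref{lem:span} and \eqref{eq:chain}; for $\theta=\pi/2$ it holds because $Y$ is inner. So the components of $y^-$ lie in $\N$ and have $b=c=0$. By \eqref{eq:cauchy}, those along $\be^\perp$ vanish, as they have $a=0$, and those along $\bn^\perp$ vanish, as they have $d=0$. These two planes span $\RR^3$, hence $y^-=0$.
\end{proof}

The extension of $x^\theta$ attains the bound of Lemma \ref{lem:cyc}. Being a collision-free minimizer in $\Lambda_\theta$, it solves \eqref{eq:newton} for all times. We keep the name $x^\theta$ for it.

We turn to choreographies satisfying \eqref{eq:odd}, which we call \emph{odd}. For such a loop $y_0(0)=y_1(2)=0$, and the action over a period is $6\A([0,2];y)$. The loop $y_j^\dagger(t)=y_{1-j}(2-t)$ is odd as well, since it is generated by $-\gamma(t+6)$.

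\begin{lemma}\label{lem:odd}
Every odd choreography $y$ in $\RR^N$ satisfies $\A([0,2];y)\ge2m(\pi/2)$, with equality if and only if it is congruent to $x^{\pi/2}$.
\end{lemma}
\begin{proof}
We have $b(y)=b(y^\dagger)=0$, $c(y^\dagger)=-c(y)$ and $d(y^\dagger)=d(y)$. So $Y=(y\oplus y^\dagger)/\sqrt2$ lies in $K_{\pi/2}$, and by \eqref{eq:mid}
\[
2m(\pi/2)\le2\A(Y)\le\A(y)+\A(y^\dagger)=\A([0,2];y).
\]
The loop $x^{\pi/2}$ attains this bound. If $y$ attains it, then $y$, $y^\dagger$ and $Y$ have the same mutual distances on $[0,1]$, hence the same value $c\cdot d=0$. Thus $y$ and $y^\dagger$ lie in $K_{\pi/2}$, and both are minimizers. It follows that $y$ has no collision and is congruent to $x^{\pi/2}$ on $[0,1]$. As a collision-free minimizer among odd choreographies it solves \eqref{eq:newton}, so the congruence holds for all times.
\end{proof}

\begin{lemma}\label{lem:syz}
A collision-free odd choreography solving \eqref{eq:newton} is congruent to $x^{\pi/2}$ if and only if it is never collinear for $t\in(0,2)$.
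\end{lemma}
\begin{proof}
By Lemma \ref{lem:real}, $x=x^{\pi/2}$ spans $\be^\perp$. Suppose that it is collinear at $t_0\in(0,1]$. Then it has a nonzero component $z\in\N$ with $z(t_0)=0$ and $b=0$, and \eqref{eq:bvp} gives $z(0)\cdot\dot z(0)=0$. Let $\tilde z$ equal $z$ on $[0,t_0]$ and vanish afterwards. It has $b=c=d=0$, and integration by parts yields $\widehat Q(\tilde z)=Q_x(\tilde z)=0$. By \eqref{eq:cauchy} $\tilde z=0$, hence $z=0$, a contradiction. The interval $[1,2)$ is covered by \eqref{eq:ext}.

Conversely, let $y$ be an odd solution which is not collinear on $(0,2)$. Oddness gives $y(0)[q]=0$ and $\dot y(0)[p]=0$. So the angular momentum vanishes, and $y$ moves in the span of $y(0)[p]$ and $\dot y(0)[q]$. These two vectors are independent, as the motion is not collinear.

The components $z^1,z^2$ of $y$, in an orthonormal basis of this plane, form a basis of $E$ at each $t\in(0,2)$. Define $P(t):E\to E$ by $\dot z^l=Pz^l$. It is symmetric because the angular momentum vanishes. Since $\det(z^1,z^2)$ has a simple zero at $t=0$, we have $P=O(1/t)$ there. Let $w_{ij}$ be computed along $y$. Equation \eqref{eq:newton} says that $z\cdot(\dot P+P^2)z=-\sum_{i<j} w_{ij}|z_i-z_j|^2$, which gives Picone's identity
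\[
|\dot z|^2-\sum_{i<j}w_{ij}|z_i-z_j|^2=|\dot z-Pz|^2+\frac d{dt}(z\cdot Pz).
\]
Let $z$ be a smooth scalar odd choreography. Then $z(0)\in\RR p$, so $z=\hat z+r$, where $\hat z$ is a constant linear combination of $z^1,z^2$ and $r=O(t)$. As $t\to0$,
\[
z\cdot Pz=\hat z\cdot\dot{\hat z}+2\,r\cdot\dot{\hat z}+r\cdot Pr\longrightarrow\hat z(0)\cdot\dot{\hat z}(0)=0 .
\]
The same argument for $y^\dagger$ and $z^\dagger$ treats $t\to2$. Therefore the form $Q_y$, taken over $[0,2]$, vanishes at $y$ and is nonnegative at $x^{\pi/2}$. Inequality \eqref{eq:tan} on $[0,2]$ gives $\A([0,2];y)\le2m(\pi/2)$, and Lemma \ref{lem:odd} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:marchal} and \ref{thm:eight}]
Theorem \ref{thm:marchal} collects Lemmas \ref{lem:real}, \ref{lem:cont}, \ref{lem:nondeg} and \ref{lem:cyc}.

The planar choreographies satisfying \eqref{eq:odd} and \eqref{eq:cyc} correspond to a subspace of $\Gamma_{\pi/2}$ which contains $x^{\pi/2}$. So the first claim of Theorem \ref{thm:eight} follows from Lemma \ref{lem:real}. Those satisfying only \eqref{eq:cyc} form a subspace of $\Lambda_{\pi/2}$, again containing $x^{\pi/2}$. Part (1) then follows from Lemma \ref{lem:cyc}: the rotation must preserve $\be^\perp$, and is thus the identity or a half-turn. Parts (2) and (3) are Lemmas \ref{lem:odd} and \ref{lem:syz}.
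\end{proof}

\appendix
\section{A Compactness Lemma}

\begin{lemma}\label{lem:comp}
Let $(x^n)$ be a sequence of paths in $\ell^2$, bounded in $H^1(0,1)$. After each $x^n$ is replaced by a congruent path, a subsequence converges uniformly and weakly in $H^1$.
\end{lemma}
\begin{proof}
Let $(t_l)_{l\ge1}$ be dense in $[0,1]$. By the Gram--Schmidt process we may assume that, for all $n$ and $l$, the three vectors $x^n_j(t_l)$ lie in the span of the first $3l$ coordinate vectors. For fixed $l$ they form a bounded set in a finite-dimensional space. A diagonal subsequence therefore converges at every $t_l$. The paths are uniformly $\frac12$-H\"older continuous, so the convergence is uniform. Boundedness in $H^1$ gives the weak convergence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} A. Albouy and A. Chenciner, \emph{Le probl\`eme des $n$ corps et les distances mutuelles}, Invent. Math. 131 (1998).
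\bibitem{BFT} V. Barutello, D. L. Ferrario and S. Terracini, \emph{Symmetry groups of the planar three-body problem and action-minimizing trajectories}, Arch. Ration. Mech. Anal. 190 (2008).
\bibitem{BT} V. Barutello and S. Terracini, \emph{Action minimizing orbits in the $n$-body problem with simple choreography constraint}, Nonlinearity 17 (2004).
\bibitem{BTV} V. Barutello, S. Terracini and G. Verzini, \emph{Entire parabolic trajectories as minimal phase transitions}, arXiv:1105.3358.
\bibitem{BBL} R. Benguria, H. Brezis and E. H. Lieb, \emph{The Thomas--Fermi--von Weizs\"acker theory of atoms and molecules}, Comm. Math. Phys. 79 (1981).
\bibitem{CGH} R. Calleja, C. Garc\'ia-Azpeitia, O. H\'enot, J.-P. Lessard and J. D. Mireles James, \emph{From the Lagrange triangle to the figure eight choreography: proof of Marchal's conjecture}, arXiv preprint (2024).
\bibitem{C1} A. Chenciner, \emph{Action minimizing solutions of the Newtonian $n$-body problem: from homology to symmetry}, Proc. ICM Beijing 2002, vol. III.
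\bibitem{C2} A. Chenciner, \emph{Some facts and more questions about the Eight}, in Topological Methods, Variational Methods and Their Applications, World Scientific, 2003.
\bibitem{CF} A. Chenciner and J. F\'ejoz, \emph{Unchained polygons and the $N$-body problem}, Regul. Chaotic Dyn. 14 (2009).
\bibitem{CFM} A. Chenciner, J. F\'ejoz and R. Montgomery, \emph{Rotating Eights I: the three $\Gamma_i$ families}, Nonlinearity 18 (2005).
\bibitem{CM} A. Chenciner and R. Montgomery, \emph{A remarkable periodic solution of the three-body problem in the case of equal masses}, Ann. of Math. 152 (2000).
\bibitem{Co} R. Connelly, \emph{Rigidity and energy}, Invent. Math. 66 (1982).
\bibitem{FT} D. L. Ferrario and S. Terracini, \emph{On the existence of collisionless equivariant minimizers for the classical $n$-body problem}, Invent. Math. 155 (2004).
\bibitem{KS} T. Kapela and C. Sim\'o, \emph{Computer assisted proofs for nonsymmetric planar choreographies and for stability of the Eight}, Nonlinearity 20 (2007).
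\bibitem{KZ} T. Kapela and P. Zgliczy\'nski, \emph{The existence of simple choreographies for the $N$-body problem: a computer-assisted proof}, Nonlinearity 16 (2003).
\bibitem{Ma} C. Marchal, \emph{The family $P_{12}$ of the three-body problem: the simplest family of periodic orbits, with twelve symmetries per period}, Celestial Mech. Dynam. Astronom. 78 (2000).
\bibitem{Mo} C. Moore, \emph{Braids in classical dynamics}, Phys. Rev. Lett. 70 (1993).
\bibitem{Yu} G. Yu, \emph{Simple choreographies of the planar Newtonian $N$-body problem}, Arch. Ration. Mech. Anal. 225 (2017).
\end{thebibliography}
\end{document}
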